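\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\OO}{\mathcal O}
\newcommand{\Cp}{{\mathbb C_p}}
\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title{The embedding dimension of $p$-adic Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

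\begin{abstract}
This article treats the $p$-adic counterpart of Forster's problem: find
the smallest affine space in which all smooth rigid analytic Stein spaces
of dimension~$n$ embed. Over~$\Cp$, and for $n\ge3$, the answer is~$2n$.
This lowers the bound $2n+1$ given by L\"utkebohmert in 1973. Over~$\Qp$,
or any complete extension that is not algebraically closed, the answer
is $2n+1$ for all~$n$. The embeddings come from an analytic Whitney
trick, which rests on the vanishing of zero-cycles on affinoid surfaces
over~$\Cp$. The lower bounds are attained by complements of projective
hypersurfaces.
\end{abstract}

\section*{Introduction}

The embedding theorem of Remmert, Narasimhan~\cite{Na} and
Bishop~\cite{Bi} realizes every complex Stein manifold of dimension~$n$ as
a closed submanifold of~$\mathbb C^{2n+1}$. Forster~\cite{Fo} raised the
problem of the best possible dimension. By the work of Eliashberg and
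Gromov~\cite{EG} and Sch\"urmann~\cite{Sc}, it is
$\lfloor 3n/2\rfloor+1$ for $n\ge2$. For algebraic embeddings of smooth
complex affine varieties, on the other hand, Bloch, Murthy and
Szpiro~\cite{BMS} showed that $2n+1$ cannot be lowered.

Stein spaces were introduced in rigid analytic geometry by
Kiehl~\cite{Ki}, and L\"utkebohmert~\cite[\S4]{Lu73} extended the
embedding theorem to them. For a complete valued extension~$K$ of~$\Qp$,
let $e_K(n)$ be the least integer~$N$ such that every smooth Stein space
of dimension~$n$ over~$K$ has a closed immersion into~$\A^N$.
L\"utkebohmert's bound is $e_K(n)\le 2n+1$. We know of no earlier
improvement of it, nor of a determination of $e_K(n)$ for any $n\ge2$.

\bigbreak

We prove (Theorem~\ref{thm:main}) that
\[
e_\Cp(n)=2n\quad\text{for $n\ge3$,}
\]
and that
\[
e_K(n)=2n+1\quad\text{for $n\ge1$, if $K$ is not algebraically closed.}
\]
We also have $e_\Cp(1)=3$. For closed subfields of~$\Cp$, one value
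remains undetermined: we show only that $e_\Cp(2)$ is $4$ or~$5$.

The main part is the construction of embeddings in~$\A^{2n}$. As
in~\cite{Bi,EG}, we first fix $n$ functions that make the members of an
affinoid exhaustion finite over polydiscs. On each of these affinoids,
$n$~further generic functions leave finitely many double points. We remove
them one at a time, in analogy with Whitney's theorem~\cite{Wh} on
embeddings in~$\mathbb R^{2n}$. Two facts make this possible:
\begin{itemize}
\item on a smooth affinoid surface over~$\Cp$, three sections of a line
bundle that cut out a single reduced point can be combined into two
sections that cut out the same point;
\item for $n\ge3$, a double point lies on a surface, in the space of pairs
of points, which avoids the region where the map is already an embedding.
\end{itemize}
The first fact is an affinoid analogue of Vaserstein's stable range
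theorem over~$\Fpb$~\cite{VS}. It uses that the residue field of~$\Cp$ is
$\Fpb$ and that its value group is~$\mathbb Q$. The second fact provides
the approximation needed to pass from affinoids to Stein spaces.

\bigbreak

Section~1 proves the statement on surfaces. Section~2 removes the double
points and constructs the embeddings. Section~3 transposes the
self-intersection obstruction of~\cite{BMS} to rigid geometry, finds
examples in which it is non-zero, and deduces the main theorem.

\subsection*{Notations}

The field~$K$ is a complete valued extension of~$\Qp$, and $\Cp$ is the
completion of an algebraic closure of~$\Qp$. Analytic spaces are rigid
spaces over~$K$, and their points are the classical ones. Smooth spaces
have pure dimension. An \emph{embedding} is a closed immersion. A
\emph{polydisc} is a closed polydisc $\B^N(\rho)$ with centre~$0$ and
radius $\rho\in|K^\times|$, and $\|z\|=\max|z_j|$.

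A \emph{Stein manifold} is a smooth Stein space of finite dimension
$n\ge1$. By~\cite[\S4]{Lu73}, these are exactly the smooth closed analytic
subspaces of positive dimension of the affine spaces~$\A^N$; the reader
may take this as a definition.

Finite modules over affinoid algebras carry their canonical Banach
topology. Surjectivity is an open condition on continuous linear maps
between two Banach spaces. Hence the tuples that generate a given finite
module, or a given finite algebra, form an open set. A property holds for
a \emph{generic} element of a Banach space if it holds on a countable
intersection of dense open sets. By Baire's theorem, it then holds
somewhere in each non-empty open set.

\section{Projective modules on affinoid surfaces}

In this section $K=\Cp$.

\subsection{Zero-cycles}

\begin{lem}\label{lem:curve}
Let $Y$ be a smooth connected projective curve over~$\Cp$, and let
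$\Omega\subset Y(\Cp)$ be non-empty and open for the $p$-adic topology.
Every point of~$Y$ has a positive multiple that is linearly equivalent to
a divisor supported in~$\Omega$.
\end{lem}

\begin{proof}
Let $J$ be the Jacobian of~$Y$, of dimension~$g$. The classes of degree
zero divisors supported in~$\Omega$ form a subgroup of~$J(\Cp)$. The
Abel--Jacobi map $Y^g\to J$ is \'etale on a dense Zariski open set, which
meets~$\Omega^g$. So this subgroup is open.

The quotient of $J(\Cp)$ by an open subgroup is
torsion~\cite[Theorem~4.1]{Co}. Indeed, Raynaud's uniformization filters
$J(\Cp)$ with three graded pieces: the points of a formal group, on which
multiplication by~$p^k$ tends pointwise to zero; the $\Fpb$-points of a
semi-abelian variety; and the quotient of some~$\mathbb Q^r$ by a lattice
of rank~$r$. The last two are torsion. It remains to apply this to the
class of $y-y_0$, where $y\in Y$ and $y_0\in\Omega$.
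\end{proof}

Part~(i) of the next statement is classical; see~\cite{vdP}.

\begin{prop}\label{prop:cycles}
Let $A$ be a smooth affinoid $\Cp$-algebra of dimension~$d$.
\begin{enumerate}
\item If $d=1$, then $\Pic A$ is a torsion group.
\item If $d=2$, then every module of finite length has class zero
in~$K_0(A)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Elkik's algebraization theorem (\cite[Th\'eor\`eme~7]{El};
see~\cite[\S3.1]{Te} for non-discrete valuations), $\Sp A$ is the
intersection of a closed algebraic subvariety $V\subset\A^N$ with the unit
polydisc. We may take $V$ smooth of dimension~$d$: it suffices to invert a
regular function that vanishes where this fails and is close to~$1$
on~$\Sp A$.

Call a point of~$V$ \emph{outer} if it is not in~$\Sp A$, and let
$G\subset CH_0(V)$ be the subgroup generated by the outer points. On a
closed irreducible curve of~$V$, some coordinate is unbounded, so the outer
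points form a non-empty open set. Lemma~\ref{lem:curve}, applied to the
smooth projective models of such curves, shows that $CH_0(V)/G$ is torsion.
Since $A$ is flat over~$\OO(V)$, the homomorphism
$CH_0(V)\to K_0(V)\to K_0(A)$ kills~$G$ and sends $x\in\Sp A$
to~$[A/\m_x]$. Taking determinants gives~(i).

Suppose that $d=2$. An outer point~$y$ has a coordinate with $|z_j(y)|>1$.
It lies on a closed irreducible curve contained in $\{z_j=z_j(y)\}$, all of
whose points are outer. The normalization of this curve is a smooth affine
curve over an algebraically closed field, so its Picard group is divisible.
Thus $G$ is divisible. By Roitman's theorem in its affine form~\cite{BMS},
the group $CH_0$ of a smooth affine variety of dimension at least two over
an algebraically closed field of characteristic zero is torsion-free. Hence
$CH_0(V)/G$ is torsion-free. It is also torsion, so it is zero.
\end{proof}

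\subsection{The group $SK_1$ of an affinoid curve}

\begin{prop}\label{prop:SK1}
Let $B$ be an affinoid $\Cp$-algebra of pure dimension one, possibly
singular. Then $SK_1(B)=0$.
\end{prop}

\begin{proof}
Nilpotent ideals do not affect~$SK_1$, so we assume that $B$ is reduced.
In dimension one, $P\mapsto[P]-1$ is a homomorphism $\Pic B\to K_0(B)$.
The product in $K$-theory therefore gives a bilinear pairing
\[
\mathbb C_p^\times\times\Pic B\longrightarrow SK_1(B),\qquad
\langle\lambda,P\rangle=\lambda\cdot([P]-1).
\]
Its values generate~$SK_1(B)$. To see this, invert the elements of~$B$
that lie in no minimal prime and in no singular maximal ideal. The
resulting ring is semilocal, so its $SK_1$ vanishes. By the localization
sequence~\cite[V.7.1]{We} and d\'evissage, $SK_1(B)$ is generated by the
classes $\lambda\cdot[B/\m]=-\langle\lambda,\m\rangle$, where $\m$ is a
regular maximal ideal.

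Since $\mathbb C_p^\times$ is divisible, it is enough to show that
$\langle\cdot,P\rangle=0$ for $P$ in a set of generators of
$\Pic B\otimes\mathbb Q$. Let $\widetilde B$ be the normalization and
$\mathfrak c$ the conductor. Milnor patching gives an exact sequence
\[
\widetilde B^\times\longrightarrow(\widetilde B/\mathfrak c)^\times
\overset{\partial}{\longrightarrow}\Pic B\longrightarrow\Pic\widetilde B,
\]
whose last term is torsion by~\ref{prop:cycles}(i). By the open mapping
theorem, $\partial$ kills a neighbourhood of~$1$ in the finite-dimensional
algebra~$\widetilde B/\mathfrak c$. A unipotent element~$u$ of this algebra
satisfies $u^{p^k}\to1$, so $\partial u$ is torsion. As $\Qb$ is dense
in~$\Cp$, we are reduced to $P=\partial(1-e+\mu e)$, where $e$ is an
idempotent and $\mu\in\Qb^\times$.

If $P$ is the image of the idempotent matrix~$\pi$, then
$\langle\lambda,P\rangle$ is represented by
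$\operatorname{diag}(\lambda\pi+1-\pi,\lambda^{-1})$. For $\lambda$ close
to~$1$, this matrix of determinant one is close to the identity, and hence
is a product of elementary matrices. So we may also assume that
$\lambda\in\Qb^\times$.

Let $B_0=\Qb+t(t-1)\Qb[t]$ be the ring of the nodal cubic. Sending $t$ to a
lift of~$e$ in~$\widetilde B$ maps the conductor square of~$B_0$ to that
of~$B$. Hence $\langle\lambda,P\rangle$ comes from~$SK_1(B_0)$. This group
is isomorphic to~$K_2(\Qb)$ by~\cite{Kr}. Finally $K_2(\Qb)=0$, since it is
torsion~\cite{Ga} and uniquely divisible~\cite{BT}.
\end{proof}

\subsection{Reducing the number of generators}

The arguments of this subsection follow those used for algebraic surfaces
in~\cite{MS,VS}.

\begin{prop}\label{prop:surface}
Let $A$ be a smooth affinoid $\Cp$-algebra of dimension two, $L$ an
invertible module and $\m$ a maximal ideal. Let $s_1,s_2,s_3$
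generate~$\m L$, with $s_3\notin\m^2L$. Then there are $a_1,a_2\in A$ such
that $s_1+a_1s_3$ and $s_2+a_2s_3$ generate~$\m L$.
\end{prop}

We first establish two lemmas.

\begin{lem}\label{lem:free}
Over an affinoid $\Cp$-algebra of dimension at most two, every stably free
module of rank two is free.
\end{lem}

\begin{proof}
By Bass's cancellation theorem, the module is the kernel of a unimodular
row $(a,b,c)$. By prime avoidance, we may add multiples of~$c$ to $a$
and~$b$ so that the quotient by $(a,b)$ is a finite-dimensional
$\Cp$-algebra. In such an algebra every unit is a square. The row is thus
equivalent to one of the form $(a,b,d^2)$, and any unimodular row of this
form is a row of an invertible matrix~\cite{ST}.
\end{proof}

\begin{lem}\label{lem:lift}
Let $A$ be as in~\ref{prop:surface} and let $I$ be an invertible ideal.
Every $\alpha\in SL_2(A/I)$ lifts to~$GL_2(A)$.
\end{lem}

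\begin{proof}
The ring $A\times_{A/I}A$ is finite over~$A$, hence affinoid of dimension
two. Patch two copies of~$A^2$ along~$\alpha$ to obtain a projective
module~$P$ over it. By~\ref{prop:SK1}, $\alpha$ is stably a product of
elementary matrices. These lift to~$A$, so $P$ is stably free. It is then
free by~\ref{lem:free}. A basis of~$P$ is a pair
$\beta_1,\beta_2\in GL_2(A)$ with $\alpha\beta_1\equiv\beta_2$ modulo~$I$,
and $\beta_2\beta_1^{-1}$ lifts~$\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surface}]
Put $M=\m L$. A generator of the one-dimensional space $\Ext^1(M,L^{-1})$
defines Serre's extension
\[ 0\to L^{-1}\to P\to M\to0. \]
At~$\m$ this is the Koszul resolution, so $P$ is projective of rank two.
We have
\[ [P]-2=-(1-[L])(1-[L^{-1}])-[A/\m]. \]
The product on the right is the class of the intersection of two divisors,
which we may choose without common component. Thus $[P]=2$
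by~\ref{prop:cycles}(ii), and $P$ is free by~\ref{lem:free}. So $M$ is
generated by a pair $t=(t_1,t_2)$.

We now work on one connected component of~$\Sp A$. If $s_3$ is zero there,
we take $a_1=a_2=0$. Otherwise $I=s_3L^{-1}$ is an invertible ideal, and
$\overline M=M/As_3$ is an invertible $A/I$-module. This is clear away
from~$\m$; at~$\m$ it holds because $(A/I)_\m$ is a discrete valuation
ring.

The pairs $t$ and $(s_1,s_2)$ define two surjections
$(A/I)^2\to\overline M$. Both split, and the determinant identifies both
kernels with~$\overline M^{-1}$. Hence $(s_1,s_2)=t\alpha$ in
$\overline M\oplus\overline M$ for some $\alpha\in SL_2(A/I)$. Lift
$\alpha$ to $\beta\in GL_2(A)$ by~\ref{lem:lift}. Then $t\beta$
generates~$M$ and is congruent to $(s_1,s_2)$ modulo~$As_3$.
\end{proof}

\section{Construction of embeddings}

\subsection{General position}

\begin{lem}\label{lem:generic}
Let $V$ be an analytic space covered by countably many affinoids, and
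$\mathcal E$ a vector bundle of rank~$r$ on~$V$. Let $b\mapsto s_b$ be a
continuous affine map from a Banach space to the sections of~$\mathcal E$.
\begin{enumerate}
\item If $r>\dim V$ and the sections $s_b-s_0$ generate~$\mathcal E$, then
$s_b$ has no zero for generic~$b$.
\item If $V$ is smooth and the sections $s_b-s_0$ generate the bundle of
$1$-jets of~$\mathcal E$, then $s_b$ is transverse to the zero section for
generic~$b$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume that $V$ is affinoid and that $r$ of the sections
$s_b-s_0$ form a basis of~$\mathcal E$. Having no zero is then an open
condition. For density, write a given~$s_b$ as $(f_1,\dots,f_r)$ in this
basis. Choose small $t_1,\dots,t_r\in K$ in succession, so that $f_j+t_j$
vanishes identically on no irreducible component of the common zero set of
the $f_i+t_i$ with $i<j$. Each step excludes finitely many values and lowers
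the dimension. After $r$ steps the zero set is empty.

(ii) We may assume that $\mathcal E$ is trivial. Apply~(i) on
$V\times\PP^{r-1}$ to the sections
$(y,\lambda)\mapsto(s_b(y),\lambda\cdot ds_b(y))$ of a bundle of rank
$r+\dim V$.
\end{proof}

In this subsection and the next, $\B=\Sp T$ is a polydisc of
dimension~$n$, $W=\Sp R$ is a smooth affinoid of dimension~$n$, and
$h\colon W\to\B$ is a finite morphism. The $T$-module~$R$ is then
projective.

\begin{df}
A tuple $g\in R^q$ is \emph{generating} if $R=T[g_1,\dots,g_q]$, that is,
if $(h,g)\colon W\to\B\times\A^q$ is an embedding.
\end{df}

\begin{prop}\label{prop:weak}
\leavevmode
\begin{enumerate}
\item A generic $g\in R^{n+1}$ is generating.
\item Let $\Delta\in T$ be non-zero. For generic $g\in R^n$, the support of
the $T$-module $R/T[g]$ does not meet $\{\Delta=0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
The support of $R/T[g]$ consists of the points over which $(h,g)$ fails to
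separate geometric points or tangent vectors. The pairs of distinct points
in a fibre of~$h$ form a space of dimension at most~$n$. Those lying over
$\{\Delta=0\}$ form a space of dimension at most $n-1$.

Suppose that $\dim\ker dh\ge k$ along an irreducible closed subspace
$Y\subset W$. Since $h|_Y$ is finite and the characteristic is zero, $h|_Y$
is unramified at a general point. Hence $\dim Y\le n-k$. It follows that the
tangent lines of~$W$ killed by~$dh$ form a space of dimension at most
$n-1$. Both claims now follow from~\ref{lem:generic}(i), applied to
$g(y)-g(y')$ on the pairs and to~$dg$ on the tangent lines.
\end{proof}

\subsection{Removing double points}

In this subsection $K=\Cp$. Let $\B'=\Sp T'$ be either a smaller polydisc
in~$\B$ or the empty set. For a finite $T$-module~$M$, put
$M'=M\otimes_TT'$. This functor is exact, and $M$ has dense image in~$M'$.
We fix Banach norms on the modules~$M'$ and write $\|m\|'$ for the norm of
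the image of $m\in M$.

\begin{thm}\label{thm:whitney}
Assume that $n\ge3$. Every $n$-tuple that generates~$R'$ over~$T'$ is a
limit of generating $n$-tuples of~$R$. In particular, taking
$\B'=\emptyset$, generating $n$-tuples of~$R$ exist.
\end{thm}

To measure the failure of a tuple to be generating, decompose
$R\otimes_TR=S\oplus\Lambda$ into symmetric and antisymmetric tensors. Then
$S$ is an affinoid algebra, and $\Lambda$ is a finite $S$-module which is
projective over~$T$. Define the $T$-linear map $\delta\colon R\to\Lambda$
by $\delta u=u\otimes1-1\otimes u$, and put
\[
\Lambda(g)=\Lambda\Big/\sum_jS\,\delta g_j,\qquad
\nu(g)=\dim_\Cp\Lambda(g)\in\mathbb N\cup\{\infty\}.
\]

\begin{lem}\label{lem:nu}
The $T$-modules $\Lambda(g)$ and $R/T[g]$ have the same support. For each
integer~$k$, the set of $g\in R^n$ with $\nu(g)\le k$ is open.
\end{lem}

\begin{proof}
The algebra $R\otimes_{T[g]}R$ is the quotient of $R\otimes_TR$ by the
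elements~$\delta g_j$. Its antisymmetric part is~$\Lambda(g)$, which is
therefore the second exterior power of the $T[g]$-module~$R$. It vanishes
at a point if and only if the fibre of~$R$ there has dimension at most one.
By Nakayama's lemma, this means that $R$ is locally generated by~$1$. For
the second claim, $\nu(g)\le k$ means that the map $S^n\to\Lambda$ defined
by~$\delta g$ extends to a linear surjection
$S^n\oplus\mathbb C_p^k\to\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:whitney}]
Let $\mathcal U\subset R^n$ be the inverse image of a non-empty open set of
generating tuples of~$R'$. It is open and non-empty, and we must show that
$\nu$ vanishes somewhere on it. We proceed in four steps:
\begin{enumerate}
\item choose a tuple~$g$ in general position that minimizes~$\nu$
on~$\mathcal U$, and suppose that it has a double point~$x$;
\item find an affinoid surface~$\Sigma$ through~$x$, in the space of pairs,
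with no point over~$\B'$;
\item modify $g_1$ and~$g_2$ so that $\delta g_1$ and~$\delta g_2$ cut out
exactly~$x$ on~$\Sigma$;
\item divide $\delta g_3$ by the equation of~$\Sigma$, modulo the
other~$\delta g_j$, and so lower~$\nu$.
\end{enumerate}

\emph{Step (i).}
Choose $\Delta\neq0$ in~$T$ such that $h$ is \'etale over
$\{\Delta\ne0\}$. Over this open set, let $D\subset\Sp S$ be the space of
unordered pairs of distinct points in a fibre of~$h$, and let $D_3$ be the
space of ordered triples of distinct points in a fibre. Both are finite
\'etale over $\{\Delta\neq0\}$. There, $\Sp S$ is the disjoint union of~$D$
and the diagonal. The module~$\Lambda$ is invertible on~$D$ and zero on the
diagonal.

Elements of~$R$ take arbitrary $1$-jets at any finite set of points. So,
by~\ref{lem:generic}, \ref{prop:weak}(ii) and~\ref{lem:nu}, a generic
$g\in R^n$ has the following properties.
\begin{itemize}
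\item[(a)] The support of $\Lambda(g)$ in~$\Sp S$ is contained in~$D$.
\item[(b)] For each $I\subset\{1,\dots,n\}$, the section
$(\delta g_j)_{j\in I}$ is transverse to the zero section on~$D$.
\item[(c)] The map $(g_j)_{j\ne3}$ is constant on no triple in~$D_3$.
\item[(d)] The subspace $V\subset D_3\times\PP^1$ defined by
\[ \lambda_1\bigl(g(y_1)-g(y_0)\bigr)+\lambda_2\bigl(g(y_2)-g(y_0)\bigr)=0 \]
has dimension at most one.
\end{itemize}
Property~(c) uses $2(n-1)>n$. By (a) and~(b), the zero set $Z\subset D$
of~$\delta g$ is finite, and $\nu(g)$ is its cardinality. So the minimum
of~$\nu$ on~$\mathcal U$ is finite. By~\ref{lem:nu} it is attained on an
open set, and therefore at a tuple~$g$ satisfying (a)--(d). Fix such a~$g$,
and suppose for a contradiction that $Z$ contains a point~$x$. This point
does not lie over~$\B'$, because $g\in\mathcal U$.

Consider the $T$-linear map
\[
\Phi\colon R\oplus S^{n-1}\longrightarrow\Lambda,\qquad
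\bigl(u,(s_j)_{j\ne3}\bigr)\longmapsto\delta u+\sum_{j\ne3}s_j\,\delta g_j.
\]
It is surjective over $\{\Delta\ne0\}$. Indeed, the fibre of
$\Lambda/\sum_{j\ne3}S\,\delta g_j$ at a point of this set is the space of
antisymmetric functions on the pairs that $(g_j)_{j\ne3}$ does not separate.
These pairs are disjoint by~(c), so every such function has the
form~$\delta u$. After replacing $\Delta$ by a power, we may assume that the
image of~$\Phi$ contains~$\Delta\Lambda$. As $\Lambda$ is projective
over~$T$, we can fix a $T$-linear map
$\Psi\colon\Lambda\to R\oplus S^{n-1}$ with $\Phi\Psi=\Delta$.

From now on $g$, $x$, $\Delta$ and~$\Psi$ are fixed, and $\varepsilon>0$ is
small with respect to these data.

\emph{Step (ii).}
By~(b), the subspaces
\[
\Theta=\{\delta g_4=\dots=\delta g_n=0\},\qquad
\Gamma=\Theta\cap\{\delta g_1=\delta g_2=0\}
\]
of~$D$ are smooth of dimensions three and one; if $n=3$, then $\Theta=D$.
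The elements $\tau\in S$ for which
\[ \sigma=1-\Delta\tau \]
vanishes at~$x$ form a coset of the maximal ideal of~$x$. This ideal has
dense image in~$S'$, since $x$ does not lie over~$\B'$. We may therefore
choose $\tau$ generic in the coset, with $\|\tau\|'<\varepsilon$. Put
$\Sigma=\Theta\cap\{\sigma=0\}$. Then:
\begin{itemize}
\item[(e)] $\Sigma$ is a smooth surface, and $\delta g_3|_\Sigma$ has
non-zero differential at~$x$;
\item[(f)] the set $Q=\Sigma\cap\Gamma$ is finite, and $\Sigma\cap Z=\{x\}$;
\item[(g)] no point of~$Q$ has the same image in~$\B$ as another point
of~$\Sigma$.
\end{itemize}
These follow from~\ref{lem:generic}, because $\sigma$ may have any
differential at~$x$ and any $1$-jets at finitely many other points of~$D$.
For~(g), the pairs $(y,y')\in\Gamma\times_\B\Theta$ with $y\neq y'$ form a
space of dimension at most one. We apply~\ref{lem:generic}(i) to
$(\sigma(y),\sigma(y'))$ on the pairs that do not involve~$x$, and we
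require $\sigma$ to be non-zero at the finitely many other points of~$D$ in
the fibre of~$x$.

Since $\Delta$ is invertible modulo~$\sigma$, the surface~$\Sigma$ is
closed in~$\Sp S$. Thus $\Sigma=\Sp A$, where $A$ is a smooth affinoid
algebra, finite and unramified over~$T$. The module
\[
L=\Lambda\Big/\Bigl(\sigma\Lambda+\sum_{j\ge4}S\,\delta g_j\Bigr)
\]
is invertible over~$A$. For small~$\varepsilon$, the element~$\sigma$ is a
unit in~$S'$, so $A'=0$. Let $\mathfrak b$ be the kernel of $T\to A$. Then
$\mathfrak b$ has dense image in~$T'$, and $\Delta$ is invertible
modulo~$\mathfrak b$.

\emph{Step (iii).}
Let $w\in\B$ be the image of a point of~$Q$. By~(g), we have
$A/\m_wA=\Cp$, so $T\to A$ is surjective after localization at~$w$. Hence
there is an element $c\in T$ that vanishes at no point of~$Q$ and such that
$cA$ lies in the image of~$T$.

Let $\m\subset A$ be the ideal of~$x$. By (b) and~(f), the elements
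$\delta g_1$, $\delta g_2$ and $c\,\delta g_3$ generate~$\m L$. By~(e), the
third is not in~$\m^2L$. Proposition~\ref{prop:surface} gives
$a_1,a_2\in A$ such that the two elements $\delta g_j+a_jc\,\delta g_3$
generate~$\m L$. Each $a_jc$ is the image of $\Delta^2b_j$ for some
$b_j\in T$. By adding an element of~$\mathfrak b$, we arrange that
$\|b_j\|'<\varepsilon$. Put
\[
\tilde g_j=g_j+\Delta^2b_j\,g_3\quad(j=1,2),\qquad
\tilde g_j=g_j\quad(j\ge4).
\]
Then $\delta\tilde g_1$ and $\delta\tilde g_2$ generate~$\m L$.

This property and the bounds on $\|b_j\|'$ are open conditions on
$(b_1,b_2)\in T^2$. So we may also take $(b_1,b_2)$ generic, and we claim
that (c) then holds for $(\tilde g_j)_{j\ne3}$. Suppose that this map is
constant on a triple. The differences of the values of~$g$ on the triple
are then multiples of $(-\Delta^2b_1,-\Delta^2b_2,1,0,\dots,0)$, and by~(c)
they are not all zero. After reordering, the triple comes from the open
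part of~$V$ where $g_3(y_0)\ne g_3(y_1)$. But, by (d)
and~\ref{lem:generic}(i), the two functions
$\tilde g_j(y_0)-\tilde g_j(y_1)$, $j=1,2$, have no common zero there for
generic $(b_1,b_2)$. This proves the claim.

\emph{Step (iv).}
Define $\widetilde\Phi$ like~$\Phi$, with $\tilde g_j$ in place of~$g_j$.
Then
\begin{equation}\label{eq:phi}
\widetilde\Phi\Psi=\Delta(1+\Delta\Xi),\qquad \Xi=b_1\Xi_1+b_2\Xi_2,
\end{equation}
where $\Xi_1,\Xi_2$ are $T$-linear endomorphisms of~$\Lambda$ that depend
only on $\Psi$ and~$g_3$. By the claim, $\widetilde\Phi$ is surjective over
$\{\Delta\ne0\}$. At the points of $\{\Delta=0\}$, the map $1+\Delta\Xi$ is
locally invertible. Hence the image of~$\widetilde\Phi$
contains~$\Delta\Lambda$.

Put $J=\sum_{j\ne3}S\,\delta\tilde g_j$. By Step~(iii),
$\Lambda/(J+\sigma\Lambda)=L/\m L$, and $\delta g_3$ is zero in this
quotient. We can therefore find first $m\in\Lambda$, and then $u\in R$, such
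that
\begin{equation}\label{eq:divide}
\delta g_3\equiv\sigma m,\qquad\delta u\equiv\Delta\tau m\pmod J.
\end{equation}
Put $\tilde g_3=g_3+u$. Since $\sigma+\Delta\tau=1$, we have
$\delta\tilde g_3\equiv m$ modulo~$J$.

We check that $u$ can be taken small over~$\B'$. For small~$\varepsilon$,
the map $1+\Delta\Xi$ is invertible on~$\Lambda'$. Let $u'\in R'$ be the
first component of
\[ \Psi(1+\Delta\Xi)^{-1}(\tau\sigma^{-1}\delta g_3). \]
Its norm is $O(\varepsilon)$, with a constant that depends only on the data
fixed in Step~(i). By \eqref{eq:phi} and~\eqref{eq:divide}, we have
$\delta u'\equiv\Delta\tau m$ modulo~$J'$. Thus $u-u'\in M'$, where $M$ is
the kernel of $\delta\colon R\to\Lambda/J$. As $M$ has dense image in~$M'$,
we may change $u$ by an element of~$M$ so that $\|u\|'=O(\varepsilon)$. For
small~$\varepsilon$, the tuple~$\tilde g$ then lies in~$\mathcal U$.

Finally,
\[
\Lambda(g)=\Lambda/(J+S\sigma m),\qquad
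\Lambda(\tilde g)=\Lambda/(J+Sm).
\]
The second module is a quotient of the first, so they are equal by the
minimality of~$\nu(g)$. Hence $m\in J+S\sigma m$. Since $\sigma(x)=0$, this
gives $m\in J_x$, and so $\Lambda(g)_x=(\Lambda/J)_x$. Now $\Lambda_x$ is
free of rank one over the $n$-dimensional local ring~$S_x$, and $J$ is
generated by $n-1$ elements vanishing at~$x$. So $(\Lambda/J)_x$ has
infinite length, which contradicts the finiteness of~$\nu(g)$.
\end{proof}

\subsection{From affinoids to Stein manifolds}

The field~$K$ is again arbitrary. Let $X\subset\A^N$ be a Stein manifold of
dimension~$n$, and put $X_i=X\cap\B^N(|p|^{-i})$ for $i\ge0$. After
rescaling, $X_0$ is not empty. The following lemma is a non-archimedean
form of Bishop's construction of almost proper maps~\cite{Bi};
compare~\cite{Lu73}.

\begin{lem}\label{lem:bishop}
There are a morphism $h\colon X\to\A^n$ and an increasing unbounded
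sequence of radii $\rho_i>1$ such that $h$ restricts to a finite morphism
$X_i\to\B^n(\rho_i)$ for all~$i$.
\end{lem}

\begin{proof}
A morphism of affinoids is finite if and only if its reduction is
finite~\cite[6.3.5]{BGR}. So a finite morphism to~$\B^n(\rho)$ stays finite
when we add functions of supremum norm less than~$\rho$.

By Noether normalization~\cite[6.1.2]{BGR}, there is a finite morphism
$f_i\colon X_i\to\B^n(1)$ whose components are restricted power series
in~$p^iz$ with integral coefficients. After truncating and translating, we
may take them to be polynomials without constant term. Then
$\|f_i\|\le|p|$ on~$X_{i-1}$.

Put $h_{-1}=0$ and $h_i=h_{i-1}+c_if_i^{m_i}$, the power being taken in
each component. Here we first choose $c_i\in K$ so that $\rho_i=|c_i|$
exceeds $i+1$, the previous radii, and the supremum of $\|h_{i-1}\|$
on~$X_i$. We then take $m_0=1$, and for $i\ge1$ we choose $m_i\ge1$ so that
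$\|c_if_i^{m_i}\|\le|p|^i$ on~$X_{i-1}$. The sequence $(h_i)$ converges on
every~$X_j$. Its limit~$h$ satisfies $\|h-c_if_i^{m_i}\|<\rho_i$ on~$X_i$,
and $c_if_i^{m_i}\colon X_i\to\B^n(\rho_i)$ is finite.
\end{proof}

\begin{prop}\label{prop:upper}
The Stein manifold~$X$ embeds in~$\A^{2n+1}$. If $K=\Cp$ and $n\ge3$, it
embeds in~$\A^{2n}$.
\end{prop}

The first assertion is L\"utkebohmert's; the same argument gives both.

\begin{proof}
Let $q=n+1$ in the first case and $q=n$ in the second. The conclusion of
Theorem~\ref{thm:whitney} holds for $q$-tuples in both cases; in the first,
this is~\ref{prop:weak}(i).

Take $h$ as in~\ref{lem:bishop}, and write $\B_i=\B^n(\rho_i)$. The open
immersion of~$X_i$ in $X_{i+1}\cap h^{-1}(\B_i)$ is finite, since $X_i$ is
finite over~$\B_i$. Therefore
\[ X_{i+1}\cap h^{-1}(\B_i)=X_i\sqcup Y_i, \]
where $Y_i$ is a smooth affinoid, possibly empty, and finite over~$\B_i$.

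We construct by induction generating $q$-tuples $g^{(i)}$ for
$X_i\to\B_i$, starting from any~$g^{(0)}$. Given~$g^{(i)}$, choose
$0<\varepsilon_i\le|p|^i$, smaller than the previous~$\varepsilon_j$, such
that every tuple within~$\varepsilon_i$ of~$g^{(i)}$ is generating. Choose
also a generating tuple for $Y_i\to\B_i$. Add a large constant to its first
component, so that the absolute value of this component everywhere exceeds
both~$\rho_i$ and the supremum of $|g_1^{(i)}|$. The two embeddings of $X_i$
and~$Y_i$ in $\B_i\times\A^q$ then have disjoint images. Together they give
a generating tuple on $X_i\sqcup Y_i$. Let $g^{(i+1)}$ be a generating tuple
on~$X_{i+1}$ that approximates it within~$\varepsilon_i$.

The tuples $g^{(i)}$ converge to some $g\in\OO(X)^q$. By the ultrametric
inequality, $g$~is generating on every~$X_i$, and $|g_1|>\rho_i$ on~$Y_i$.
Put $F=(h,g)$. At a point of $X_{j+1}\setminus X_j$, either $\|h\|>\rho_j$
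or $|g_1|>\rho_j$. Hence the inverse image of $\B^{n+q}(\rho_i)$ under~$F$
is contained in~$X_i$. Over this polydisc, $F$ is thus a base change of the
embedding $X_i\to\B_i\times\A^q$. These polydiscs form an admissible cover
of~$\A^{n+q}$, so $F$ is an embedding.
\end{proof}

\section{Optimality}

\subsection{The self-intersection obstruction}

For an affinoid~$U$, we write $K_0(U)$ for $K_0(\OO(U))$. We use
Grothendieck's $\gamma$-operations~\cite[II.4]{We}.

\begin{lem}\label{lem:self}
Let $U$ be an affinoid subdomain of a smooth closed subspace, of
dimension~$n$ and codimension $c\ge1$, of a polydisc. Then
$\gamma^c(n-[\Omega^1_U])=0$ in~$K_0(U)$.
\end{lem}

\begin{proof}
We may assume that $U=\Sp T/I$ is the closed subspace itself. Finite
projective modules over the Tate algebra~$T$ are free~\cite{Lu77}, and $T$
is regular. So the torsion module $T/I$ has class zero in~$K_0(T)$.
Restricting this class to~$U$ gives
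\[
0=\sum_j(-1)^j\bigl[\textstyle\bigwedge^j(I/I^2)\bigr]
=(-1)^c\gamma^c\bigl([I/I^2]-c\bigr).
\]
The conormal sequence shows that $[I/I^2]-c=n-[\Omega^1_U]$.
\end{proof}

The next lemma is a standard density argument; compare~\cite{Sw}.

\begin{lem}\label{lem:dense}
Let $V$ be an affine $K$-variety and $U\subset V^{\mathrm{an}}$ a non-empty
affinoid domain such that $\OO(V)$ is dense in~$\OO(U)$. A class
in~$K_0(V)$ that vanishes in~$K_0(U)$ vanishes on a principal Zariski open
subset of~$V$ containing~$U$.
\end{lem}

\begin{proof}
Write the class as $[e]-[f]$, for idempotent matrices $e,f$ over~$\OO(V)$.
After stabilization, $ue=fu$ for an invertible matrix~$u$ over~$\OO(U)$.
Approximate $u$ by a matrix~$u_0$ over~$\OO(V)$, and put
$v=fu_0e+(1-f)u_0(1-e)$. Then $ve=fv$, and $v$ is close to~$u$. So $\det v$
has no zero on~$U$, and the class vanishes on $\{\det v\ne0\}$.
\end{proof}

For a non-constant form $F\in K[z_0,\dots,z_n]$ and
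$\varepsilon\in|K^\times|$, put
\[
X_F=\{F\ne0\}^{\mathrm{an}}\subset\PP^n,\qquad
U_{F,\varepsilon}=\bigl\{z:\ |F(z)|\ge\varepsilon\|z\|^{\deg F}\bigr\}.
\]
The functions $z^\alpha/F$, for the monomials $z^\alpha$ of degree $\deg F$,
embed $X_F$ in an affine space. So $X_F$ is a Stein manifold, and
$U_{F,\varepsilon}$ is its intersection with a polydisc.

\begin{prop}\label{prop:obstruction}
Let $1\le c\le n$, and let $U=U_{F,\varepsilon}$ be non-empty. Suppose that
$X_F$ embeds in~$\A^{n+c}$, or that $U$ embeds in a polydisc of dimension
$n+c$. Then there is an algebraic hypersurface $H\subset\PP^n$, disjoint
from~$U$, such that
\[ \binom{n+c}{n}\,[\OO_{\PP^{n-c}}] \]
lies in the image of $G_0(H)\to K_0(\PP^n)$.
\end{prop}

\begin{proof}
In both cases Lemma~\ref{lem:self} applies to~$U$. Put
$\xi=1-[\OO(-1)]$, so that $\xi^c=[\OO_{\PP^{n-c}}]$. The Euler sequence
gives $n-[\Omega^1]=(n+1)\xi$. Since $\gamma_t(-\xi)=1-t\xi$, we have
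$\gamma_t((n+1)\xi)=(1-t\xi)^{-n-1}$. Hence $\binom{n+c}{n}\xi^c$ vanishes
in~$K_0(U)$. By~\ref{lem:dense}, it vanishes on the complement of a
hypersurface~$H$ disjoint from~$U$. The localization sequence for~$G_0$
concludes the proof.
\end{proof}

\subsection{Fields that are not algebraically closed}

\begin{prop}\label{prop:nonclosed}
Assume that $K$ is not algebraically closed. For every $n\ge1$, there is a
form~$F$ such that $X_F$ does not embed in~$\A^{2n}$.
\end{prop}

\begin{proof}
Let $t_n$ be a common denominator of the Todd polynomials of degree less
than~$n$. The field~$K$ is not real closed, since $-1$ is a sum of squares
in~$\Qp$. By the Artin--Schreier theorem, there is an algebraic element
over~$K$ of degree
\[ d>n!\,t_n\binom{2n}{n}. \]
Let $\theta_1,\dots,\theta_d$ be its conjugates, and put
\[
F=\prod_{j=1}^dl_j,\qquad l_j=z_0+\theta_jz_1+\dots+\theta_j^nz_n.
\]
Any $n+1$ of the~$l_j$ are linearly independent. So, for small
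$\eta\in|K^\times|$, each $z\in\PP^n(\overline K)$ satisfies
$|l_j(z)|<\eta\|z\|$ for at most $n$ indices~$j$. We take $\eta$ so small
that $U=U_{F,\eta^d}$ is also non-empty. If $z\notin U$, the inequality
holds for at least one index.

Consider a closed point outside~$U$, of degree~$e$. Count the pairs $(z,j)$
such that $z$ is a geometric point above it and $|l_j(z)|<\eta\|z\|$. The
Galois group preserves absolute values, and acts transitively both on these
points~$z$ and on the indices~$j$. The number of pairs is therefore a
multiple of~$d$, and equals $ke$ for some $1\le k\le n$. Thus $d$
divides~$n!\,e$.

Suppose that $X_F$ embeds in~$\A^{2n}$, and let $H$ be given
by~\ref{prop:obstruction} with $c=n$. We compare Euler characteristics with
degrees of points, as in~\cite{ELW}. By resolution of singularities,
$G_0(H)$ is generated by the classes $R\pi_*\OO_Z$, for morphisms
$\pi\colon Z\to H$ with $Z$ smooth and projective of dimension less
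than~$n$. By the Riemann--Roch theorem, $t_n\chi(\OO_Z)$ is the degree of a
zero-cycle on~$Z$, and hence of one on~$H$. As $H$ is disjoint from~$U$, the
integer~$d$ divides $n!\,t_n\chi(\alpha)$ for all $\alpha\in G_0(H)$. So $d$
divides $n!\,t_n\binom{2n}{n}$, contrary to its choice.
\end{proof}

\subsection{Algebraically closed fields}

The next example uses Koll\'ar's construction~\cite{Ko} of singular
hypersurfaces on which every curve has degree divisible by a given prime.

\begin{prop}\label{prop:closed}
Assume that $K$ is algebraically closed.
\begin{enumerate}
\item For $n\ge2$, there is a form~$F$ such that $X_F$ does not embed
in~$\A^{2n-1}$, and $U_{F,1}$ does not embed in a polydisc of dimension
$2n-1$.
\item There is a Stein manifold of dimension one that does not embed
in~$\A^2$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $k$ be the residue field of~$K$, and $\ell>2n$ a prime different
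from~$p$. Let $\pi\colon\PP^{n-1}_k\to\PP^n_k$ be the finite morphism given
by $n+1$ general forms of degree~$\ell$. Its fibres have at most $n$ points.
Indeed, $n+1$ distinct points impose independent conditions on forms of
degree~$\ell$. Requiring them to have the same image is thus a condition of
codimension~$n^2$ on the forms, whereas the points depend on only $n^2-1$
parameters. Let $H_0$ be the image of~$\pi$.

For a coherent sheaf~$\mathcal F$ on~$\PP^n$, put
$\chi_1(\mathcal F)=\chi(\mathcal F(1))-\chi(\mathcal F)$. We claim that
$\ell$ divides $\chi_1(\mathcal F)$ whenever $\mathcal F$ is supported
on~$H_0$. First let $\mathcal F=\pi_*\mathcal G$. Then
$\chi_1(\mathcal F)=P(\ell)-P(0)$, where $P$ is the Hilbert polynomial
of~$\mathcal G$. Since $P$ is integer-valued of degree less than~$\ell$, its
coefficients are $\ell$-integral, and the claim holds. Next let
$Z\subset H_0$ be integral, and choose an integral
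$Z'\subset\pi^{-1}(Z)$ mapping onto~$Z$. The degree~$e$ of $Z'\to Z$ is the
product of an integer at most~$n$ and a power of~$p$, so it is prime
to~$\ell$. The class $[\pi_*\OO_{Z'}]-e[\OO_Z]$ is supported in smaller
dimension. The claim follows by d\'evissage and induction on the dimension.

Lift an equation of~$H_0$ to a form~$F$ over the valuation ring~$\OO_K$.
Then $U=U_{F,1}$ consists of the points whose reduction is not in~$H_0$. Let
$Z\subset\PP^n_K$ be an integral closed subscheme disjoint from~$U$. Its
closure over~$\OO_K$ is flat. The special fibre therefore has the same
Hilbert polynomial as~$Z$, and its closed points are reductions of points
of~$Z$, so they lie in~$H_0$. Thus $\ell$ divides~$\chi_1(\OO_Z)$.

If one of the two embeddings existed, Proposition~\ref{prop:obstruction}
with $c=n-1$ would show that $\ell$ divides
$\binom{2n-1}{n}\chi_1(\OO_{\PP^1})=\binom{2n-1}{n}$. This is impossible,
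since $\ell>2n$.

(ii) Let $Y$ be a smooth projective curve of genus two with good reduction.
Choose a point~$y$ whose reduction~$\bar y$ is such that $2\bar y$ is not a
canonical divisor. Put $V=Y\setminus\{y\}$, and let $U$ be the affinoid of
points that do not reduce to~$\bar y$; then $\OO(V)$ is dense in~$\OO(U)$.
If $V^{\mathrm{an}}$ embeds in~$\A^2$, then $[\Omega^1_U]=1$
by~\ref{lem:self}. By~\ref{lem:dense}, the line bundle~$\Omega^1$ is trivial
on a Zariski neighbourhood of~$U$. So $Y$ has a canonical divisor supported
outside~$U$. This divisor reduces to~$2\bar y$, a contradiction.
\end{proof}

\subsection{The embedding dimension}

\begin{thm}\label{thm:main}
Let $K$ be a complete valued extension of~$\Qp$, and let $n\ge1$. Then
$2n\le e_K(n)\le2n+1$. Moreover:
\begin{enumerate}
\item if $K$ is not algebraically closed, or if $n=1$, then $e_K(n)=2n+1$;
\item if $K=\Cp$ and $n\ge3$, then $e_K(n)=2n$.
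\end{enumerate}
\end{thm}

\begin{proof}
The upper bounds are Proposition~\ref{prop:upper}. The lower bounds are
Propositions \ref{prop:nonclosed} and~\ref{prop:closed}.
\end{proof}

\begin{cor}
Let $n\ge3$.
\begin{enumerate}
\item Every smooth affinoid $\Cp$-algebra of dimension~$n$ is a quotient of
the Tate algebra in $2n$ variables, and $2n-1$ variables do not always
suffice.
\item There are smooth affine varieties of dimension~$n$ over~$\Cp$ that
embed in~$\A^{2n}$ analytically but not algebraically.
\end{enumerate}
\end{cor}

\begin{proof}
For~(i), apply Theorem~\ref{thm:whitney} to a Noether normalization, and
rescale the generating tuple so that it is power-bounded. The affinoid
$U_{F,1}$ of~\ref{prop:closed}(i) needs $2n$ variables. For~(ii), transport
the examples of~\cite{BMS} by a field isomorphism $\mathbb C\simeq\Cp$, and
apply Theorem~\ref{thm:main}(ii) to their analytifications.
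\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} H.~Bass and J.~Tate, The Milnor ring of a global field, in
\emph{Algebraic $K$-theory II}, Lecture Notes in Math. 342, Springer, 1973.

\bibitem{Bi} E.~Bishop, Mappings of partially analytic spaces,
\emph{Amer. J. Math.} 83 (1961).

\bibitem{BMS} S.~Bloch, M.~P. Murthy and L.~Szpiro, Zero cycles and the
number of generators of an ideal, \emph{M\'em. Soc. Math. France} 38 (1989).

\bibitem{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert,
\emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem{Co} R.~Coleman, Torsion points on curves and $p$-adic abelian
integrals, \emph{Ann. of Math.} 121 (1985).

\bibitem{EG} Y.~Eliashberg and M.~Gromov, Embeddings of Stein manifolds of
dimension~$n$ into the affine space of dimension $3n/2+1$,
\emph{Ann. of Math.} 136 (1992).

\bibitem{El} R.~Elkik, Solutions d'\'equations \`a coefficients dans un
anneau hens\'elien, \emph{Ann. Sci. \'Ecole Norm. Sup.} 6 (1973).

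\bibitem{ELW} H.~Esnault, M.~Levine and O.~Wittenberg, Index of varieties
over Henselian fields and Euler characteristics of coherent sheaves,
\emph{J. Algebraic Geom.} 24 (2015).

\bibitem{Fo} O.~Forster, Plongements des vari\'et\'es de Stein,
\emph{Comment. Math. Helv.} 45 (1970).

\bibitem{Ga} H.~Garland, A finiteness theorem for $K_2$ of a number field,
\emph{Ann. of Math.} 94 (1971).

\bibitem{Ki} R.~Kiehl, Theorem A und Theorem B in der nichtarchimedischen
Funktionentheorie, \emph{Invent. Math.} 2 (1967).

\bibitem{Ko} J.~Koll\'ar et al., Trento examples, in \emph{Classification of
irregular varieties}, Lecture Notes in Math. 1515, Springer, 1992.

\bibitem{Kr} M.~Krusemeyer, Fundamental groups, algebraic $K$-theory, and a
problem of Abhyankar, \emph{Invent. Math.} 19 (1973).

\bibitem{Lu73} W.~L\"utkebohmert, Steinsche R\"aume in der
nichtarchimedischen Funktionentheorie, \emph{Schriftenreihe Math. Inst.
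Univ. M\"unster} (2) 6 (1973).

\bibitem{Lu77} W.~L\"utkebohmert, Vektorraumb\"undel \"uber
nichtarchimedischen holomorphen R\"aumen, \emph{Math. Z.} 152 (1977).

\bibitem{MS} M.~P. Murthy and R.~G. Swan, Vector bundles over affine
surfaces, \emph{Invent. Math.} 36 (1976).

\bibitem{Na} R.~Narasimhan, Imbedding of holomorphically complete complex
spaces, \emph{Amer. J. Math.} 82 (1960).

\bibitem{vdP} M.~van der Put, The class group of a one-dimensional affinoid
space, \emph{Ann. Inst. Fourier} 30 (1980).

\bibitem{Sc} J.~Sch\"urmann, Embeddings of Stein spaces into affine spaces
of minimal dimension, \emph{Math. Ann.} 307 (1997).

\bibitem{Sw} R.~G. Swan, Topological examples of projective modules,
\emph{Trans. Amer. Math. Soc.} 230 (1977).

\bibitem{ST} R.~G. Swan and J.~Towber, A class of projective modules which
are nearly free, \emph{J. Algebra} 36 (1975).

\bibitem{Te} M.~Temkin, Altered local uniformization of Berkovich spaces,
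\emph{Israel J. Math.} 221 (2017).

\bibitem{VS} L.~N. Vaserstein and A.~A. Suslin, Serre's problem on
projective modules over polynomial rings, and algebraic $K$-theory,
\emph{Math. USSR Izv.} 10 (1976).

\bibitem{We} C.~Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145,
Amer. Math. Soc., 2013.

\bibitem{Wh} H.~Whitney, The self-intersections of a smooth $n$-manifold in
$2n$-space, \emph{Ann. of Math.} 45 (1944).

\end{thebibliography}

\end{document}
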